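# Strong convergence for braid groups and for extensions of free and surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a nonabelian free group of finite rank or a closed orientable hyperbolic surface group. We construct finite matrix groups $\Gamma_n$, each a quotient of $H$, such that *every* sequence of surjections $H\to\Gamma_n$ converges strongly to the regular representation. We deduce that finitely generated free-by-cyclic groups, free-by-free groups with kernel of finite rank, braid groups, and mapping class groups of genus at most two have strongly convergent representations with finite image. This answers the questions of Gao, Kunnawalkam Elayavalli and Mj.

## 1. Introduction

All groups are countable. For $x\in\mathbb C[G]$, let $\|x\|_\lambda$ be the norm of $x$ in the regular representation $\lambda_G$. Finite-dimensional unitary representations $\rho_n$ of $G$ *converge strongly* if
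$$\|\rho_n(x)\|\to\|x\|_\lambda\quad(x\in\mathbb C[G]),\qquad \operatorname{tr}\rho_n(g)\to0\quad(g\ne1),$$
where $\operatorname{tr}$ is the normalized trace. The group is *PMF* if such a sequence exists, and *PFF* if the $\rho_n$ can be chosen with finite image. Either property implies that $C^*_r(G)$ is an MF algebra.

### Previous results

Free groups are PMF by Haagerup–Thorbjørnsen [HT] and PFF by Bordenave–Collins [BC]. Limit groups are PFF by Louder–Magee [LM]. Virtually special groups are PMF by Magee–Thomas [MT] and PFF by Gao, Kunnawalkam Elayavalli, Manzoor and Patchell [GKMP], who also treat doubles and graph products. On the other hand, $\mathrm{SL}_4(\mathbb Z)$ is not PMF [MS].

The best results I know for extensions are those of Gao, Kunnawalkam Elayavalli and Mj [GKM]. They prove that $H\rtimes\Lambda$ is PFF when $\Lambda$ is exact and PFF and $H$ is finitely generated, residually finite and *amenable*. They also treat wreath products and particular free-by-cyclic groups, including Gersten's group. They ask three questions:

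- Are all free-by-cyclic groups PFF?
- Are free-by-free groups PFF?
- Is the pure braid group on four strands PFF?

### New results

Throughout, $H$ is a free group of finite rank at least $2$, or the fundamental group of a closed orientable surface of genus at least $2$.

**Theorem A.** *There are finite groups $\Gamma_n$ of signed permutation matrices, each a quotient of $H$, such that every sequence of surjective homomorphisms $\rho_n:H\to\Gamma_n$ converges strongly. In particular, $\rho_n\circ\alpha$ converges strongly, uniformly over $\alpha\in\operatorname{Aut}(H)$.*

**Theorem B.** *Let $1\to H\to G\to\Lambda\to1$ be any extension. If $\Lambda$ is exact and PFF, then so is $G$.*

**Corollary C.** *The following groups are PFF:*

1. *all finitely generated free-by-cyclic groups, and all groups $F_r\rtimes F_s$ with $r,s$ finite;*
2. *all Artin braid groups, and all braid groups of closed orientable surfaces;*
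3. *$\operatorname{Aut}(F_2)$, and the mapping class groups of orientable surfaces of genus at most $2$ with finitely many punctures;*
4. *fundamental groups of bundles over the circle or a closed orientable surface, with fibre a closed orientable surface of genus at least $2$.*

Finite rank of the kernel is necessary for free-by-free groups. If $N<F_2$ is not separable, then $\langle F_2,t\mid[t,N]=1\rangle$ is free-by-$F_2$ but not residually finite.

### Method

The starting point is the idea of Shulman and Skalski [SS] for residual finite-dimensionality of crossed products. One finds finite-dimensional representations of the kernel with *finite orbit*, sums over the orbit, and tensors with a representation of the acting group. Their problem asks for a lower bound on norms, for which one member of the orbit suffices. Strong convergence asks for an upper bound, so every member of the orbit must be good.

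We construct a random representation, depending on a large integer $m$, whose image has order at most $2^{5^m}$ and which violates a given norm bound with probability at most $e^{-c6^m}$. Some entire orbit must then be good.

Several ingredients come from elsewhere. Random signings of graphs with few short cycles were used in [MOP, OW]. Lemma 2.1 is Trevisan's extractor [T], built on [NW]. The end of Lemma 3.2 is in the spirit of the zig-zag product [ALW]. The use of exactness in Section 5 follows [GKM].

### Standard facts

Call a representation *tempered* if it is weakly contained in the regular representation.

**(F1)** If $N\trianglelefteq G$ and $\pi|_N$ is tempered, then $\pi\otimes\lambda_{G/N}\cong\operatorname{Ind}_N^G(\pi|_N)$ is tempered. If moreover $G/N$ is amenable, then $\pi$ is tempered [BHV].

**(F2)** $C^*_r(H)$ is simple and has a unique tracial state [P, dH].

**(F3)** Convergence of traces implies $\liminf\|\rho_n(x)\|\ge\|x\|_\lambda$. Strong convergence implies convergence of norms on $M_d(\mathbb C)\otimes\mathbb C[G]$ for each fixed $d$. PFF passes to subgroups and, by induction of representations, to finite-index overgroups [M, GKMP].

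**(F4)** Free groups and amenable groups are exact. Exactness passes to subgroups and extensions [BO].

## 2. A space of functions

Fix $\eta=1/100$. Let $b$ be a sufficiently large power of $2$, and put $m=b^3$. Let $V$ be a vector space over the field $\mathbb F_2$ with $\dim V\le2^b$. We write $d_{TV}$ for total variation distance, and $\operatorname{Tr}$ in this section for the field trace to $\mathbb F_2$.

**Lemma 2.1.** *Let $s\le b^4$. There are linear maps $c_j:V\to\mathbb F_2^s$, indexed by a set $J$ of size $2^{16b^2}$, with the following property. If a random element $Z$ of $V$ takes each value with probability at most $2^{-10b^4}$, and $U$ is uniform on $\mathbb F_2^s$, then*
$$\frac1{|J|}\sum_{j\in J}d_{TV}(c_jZ,U)\le\eta .$$

*Proof.* Identify $V$ with a space of polynomials over $\mathbb F_2$ of degree less than $2^b$. For $\tau=(\tau_1,\tau_2)\in(\mathbb F_{2^{2b}})^2\cong\{0,1\}^{4b}$, put
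$$\varphi_\tau(z)=\operatorname{Tr}(\tau_1z(\tau_2)),\qquad\chi_z(\tau)=(-1)^{\varphi_\tau(z)}.$$
Use the uniform probability measure on $\tau$. Counting roots gives $0\le\langle\chi_z,\chi_{z'}\rangle\le2^{-b}$ for $z\neq z'$.

Put $\delta=\eta/(2s)$. Suppose that $|h|\le1$ and that $\langle h,\chi_z\rangle>\delta$ for $M$ values of $z$. Cauchy–Schwarz, applied to the sum of these $\chi_z$, gives $M^2\delta^2\le M+M^22^{-b}$. Hence
$$M\le2\delta^{-2}.\tag{1}$$

Let $I_1,\dots,I_s\subset(\mathbb F_{4b})^2$ be the graphs of distinct polynomials of degree at most $3$. Each has $4b$ points, and any two share at most $3$. Let $J$ be the set of functions $j:(\mathbb F_{4b})^2\to\{0,1\}$, and define $(c_jz)_i=\varphi_{j|I_i}(z)$.

Suppose the conclusion fails for $Z$. Then there is a function $T:J\times\mathbb F_2^s\to\{0,1\}$ with $\mathbb E\Delta(Z)>\eta$, where
$$\Delta(z)=\mathbb E_jT(j,c_jz)-\mathbb E_{j,U}T(j,U).$$
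So $Z$ lies in $\mathcal B=\{z:\Delta(z)>\eta/2\}$ with probability greater than $\eta/2$.

Let $z\in\mathcal B$, and replace the coordinates of $U$ by those of $c_jz$ one at a time. At some step $i$ the expectation of $T$ increases by more than $\delta$. This remains true for some fixed choice of $j$ outside $I_i$. That says $\langle h,\chi_z\rangle>\delta$, where, as a function of $\tau=j|I_i$,
$$h(\tau)=\mathbb E_U\big[(-1)^{U_i}\,T\big(j,(c_jz)_1,\dots,(c_jz)_{i-1},U_i,\dots,U_s\big)\big].$$
Each earlier coordinate $(c_jz)_{i'}$ is a Boolean function of at most three specified bits of $\tau$. So at most $s2^{16b^2+8s}$ functions $h$ can arise. By (1), $|\mathcal B|\le2^{9b^4}$. Thus $\mathbb P(Z\in\mathcal B)\le2^{-b^4}$, a contradiction. ∎

Let $\mathbb K=\mathbb F_{4m}$ and $D=\mathbb K^m$. Define $\mathbb F_2$-spaces $W_1\subset W_0$ of functions $D\to\mathbb F_2$ by
$$W_0=\{\operatorname{Tr}P(X_1,\dots,X_m):\deg P\le2m\},$$
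$$W_1=\{\operatorname{Tr}(X_1P(X_2,\dots,X_m)):\deg P\le2m-1\},$$
where $P$ has coefficients in $\mathbb K$.

**Lemma 2.2.**

*(a) $W_0$ is translation invariant, and the translates of any one element span a space of dimension at most $b4^m$.*

*(b) $\dim W_1\ge6^m$. If $0\ne w\in W_1$ and $U$ is uniform on $D$, then $0\le\mathbb E(-1)^{w(U)}\le1/2$.*

*Proof.* (a) Write $P(X+h)=\sum a_{\alpha\beta}X^\alpha h^\beta$, with $|\alpha|+|\beta|\le2m$. Every translate of $P$ lies in the $\mathbb K$-span of the monomials $X^\alpha$ with $|\alpha|\le m$ and the polynomials $\sum_\alpha a_{\alpha\beta}X^\alpha$ with $|\beta|\le m$. There are $2\binom{2m}m\le4^m$ of these, and $[\mathbb K:\mathbb F_2]\le b$.

(b) Averaging over $X_1$ shows that the expectation is the proportion of zeros of $P$. For $P\neq0$ this is at most $(2m-1)/(4m)$, by the Schwartz–Zippel lemma. In particular, distinct polynomials give distinct functions. So $\dim W_1\ge\binom{3m-2}{m-1}=(27/4+o(1))^m$. ∎

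Since $\dim_{\mathbb F_2}D\le b^4$, Lemma 2.1 gives maps $c_j:V\to D$. Put
$$W=\sum_{j\in J}\{w\circ c_j:w\in W_0\}.$$
The $c_j$ are linear, so $W$ is a translation-invariant space of functions $V\to\mathbb F_2$. By Lemma 2.2(a),
$$\dim\operatorname{span}\{f(\cdot+v):v\in V\}\le|J|\,b\,4^m\qquad(f\in W).\tag{2}$$

## 3. A tail estimate for random signs

Fix a free group $F$ with basis $s_1,\dots,s_r$, and a constant $C$. We regard an $F$-set as a Schreier graph, with an edge $(y,i)$ from $y$ to $s_iy$. For a group $L$, let $L^2$ be the subgroup generated by squares.

Let $Q$ be a finite $F$-set with edge set $E=Q\times\{1,\dots,r\}$. Given $\theta:E\to V$, let $F$ act on $Y=Q\times V$ by
$$s_i(q,z)=(s_iq,\ z+\theta(q,i)).$$
We assume the following, for a large integer $g$.

**(H1)** There is a normal subgroup $L_0\trianglelefteq F$ containing no nontrivial word of length at most $2g$. All point stabilizers of $Q$ lie in $L_0$, and all point stabilizers of $Y$ lie in $L_0^2$.

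**(H2)** $|Q|\le2^b$, $\dim V\le2^b$, and $g\le b\le g^C$.

For $f=(f_e)\in W^E$, define a representation of $F$ on $\ell^2(Y)$ by
$$\rho_f(s_i)\delta_{(q,z)}=(-1)^{f_{(q,i)}(z)}\delta_{s_i(q,z)}.$$

**Proposition 3.1.** *Let $x=x^*\in\mathbb C[F]$ and $\varepsilon>0$. There are $c>0$ and $g_0$, depending only on $F,C,x,\varepsilon$, with the following property. Suppose (H1) and (H2) hold with $g\ge g_0$. Let $\sigma$ be a finite-dimensional unitary representation of $F$, and let $f$ be uniform in $W^E$. Then*
$$\mathbb P\big(\|(\rho_f\otimes\sigma)(x)\|>\|x\|_\lambda+2\varepsilon\big)\le|Y|\,(\dim\sigma)\,e^{-c6^m}.$$

The proof uses the $F$-set $\widetilde Y=Y\times(W^*)^E$. Here $s_i$ sends $(q,z,\mathbf u)$ to $(s_i(q,z),\mathbf u')$, where $\mathbf u'$ is obtained by adding the evaluation functional $\operatorname{ev}_z$ to coordinate $(q,i)$ of $\mathbf u$. The Fourier transform in $\mathbf u$ decomposes its permutation representation as
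$$\pi\cong\bigoplus_{f\in W^E}\rho_f.\tag{3}$$

Let $R\geq2$. Call a nonempty finite graph *$R$-branching* if all its degrees are at least $2$, and every non-backtracking path with $R$ edges has an interior vertex of degree at least $3$.

**Lemma 3.2.** *For fixed $R$ and large $g$, every $R$-branching subgraph $S$ of $\widetilde Y$ has at least $2^{6^m}/(4r)$ vertices.*

*Proof.* Let $a_0,a_1,\dots$ be the non-backtracking random walk on the oriented edges of $S$, with $a_0$ uniform. The transition matrix is doubly stochastic, so each $a_i$ is uniform. Given the past, any prescribed continuation of $k$ steps has probability at most $2^{-\lfloor k/R\rfloor}$. Put
$$\gamma=2^{1-\lfloor g/R\rfloor},\qquad t=b^5,\qquad\ell=gt.$$
By (H2), $\ell\gamma\to0$ as $g\to\infty$.

Let $X$ be any Schreier graph with stabilizers in $L_0$. Read the letters of $a_1,a_2,\dots$ as a path in $X$, starting at a vertex determined by $a_0$. Let $e_1,e_2,\dots$ be its unoriented edges. Any $g$ consecutive edges are distinct. Also, at most two reduced words of length $g$ lead from a given vertex to an endpoint of a given edge. Hence, if $\mathcal C$ is a set of at most $\ell$ edges determined by $a_0$, and $g\le i\le\ell$, then
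$$\mathbb P\big(e_i\in\mathcal C\cup\{e_1,\dots,e_{i-1}\}\ \big|\ a_0,\dots,a_{i-g}\big)\le2\ell\gamma.\tag{4}$$

*Step 1: given $a_0$, the head of $a_\ell$ lies over any prescribed $y\in Y$ with probability at most $2^{-2t}$.*

Take $X$ to be the Cayley graph of $F/L_0$, and start at the identity. Two words that both lead to $y$ differ by an element of $L_0^2$. Their paths in $X$ therefore define the same chain modulo $2$. So all continuations ending over $y$ have the same set $\mathcal C$ of edges of $X$ traversed an odd number of times, and $|\mathcal C|\le\ell$.

Call an index $i$ *old* if the event in (4) occurs. On a continuation ending over $y$, an edge outside $\mathcal C$ that is traversed once must be traversed again. So at least $\ell/2$ indices are old. Some residue class modulo $g$ then contains at least $t/2-1$ old indices that are at least $g$. Apply (4) successively and take a union bound over the class and the indices. The probability is at most
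$$g\,2^t(2\ell\gamma)^{t/2-1}\le2^{-2t}.$$

*Step 2: extracting an almost independent uniform variable.*

Let $(e,z)\in E\times V$ be the unoriented edge of $Y$ under $a_\ell$. Thus, if $e=(q,i)$, this edge joins $(q,z)$ to $s_i(q,z)$. Let $u\in W^*$ be the $e$-coordinate of the tail of $a_\ell$. Reversing $a_\ell$ preserves its law, fixes $(e,z)$, and replaces $u$ by $u+\operatorname{ev}_z$. Hence
$$(u,z)\ \text{ and }\ (u+\operatorname{ev}_z,z)\ \text{ have the same law.}\tag{5}$$

Let $u'$ be the $e$-coordinate of the head of $a_0$. It is a function of $(a_0,e)$. We have $u=u'$ unless one of $a_1,\dots,a_{\ell-1}$ lies over $e$. So (4), with $X=Q$, gives $\mathbb P(u\ne u')\le\eta$.

By Step 1, given $a_0$, each value of $(e,z)$ has probability at most $2^{1-2t}$. With probability at least $1-\eta$, the observed value of $e$ has conditional probability at least $\eta/|E|$ given $a_0$. In that case, given $(a_0,e)$, each value of $z$ has probability at most
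$$2^{1-2t}|E|/\eta\le2^{-10b^4}.$$
Let $U$ be uniform on $D$ and independent of the walk. Apply Lemma 2.1 conditionally and average. We obtain $j\in J$ with $d_{TV}\big((a_0,e,c_jz),(a_0,e,U)\big)\le2\eta$. Comparing $u$ with $u'$ gives
$$d_{TV}\big((u,c_jz),(u,U)\big)\le4\eta.\tag{6}$$

*Step 3: expansion.*

Define $v\in W_1^*$ by $v(w)=u(w\circ c_j)$, and let $\mu$ be the law of $v$. By (5) and (6),
$$d_{TV}\big((v,U),(v+\operatorname{ev}_U,U)\big)\le8\eta.$$
The unit vector $\phi=\sqrt\mu\in\ell^2(W_1^*)$ therefore satisfies
$$\mathbb E_U\|\phi-\phi(\cdot+\operatorname{ev}_U)\|_2^2\le\mathbb E_U\|\mu-\mu(\cdot+\operatorname{ev}_U)\|_1\le16\eta.$$
By Parseval, Lemma 2.2(b) and Cauchy–Schwarz, the left side equals
$$2\sum_{w\in W_1}|\hat\phi(w)|^2\big(1-\mathbb E(-1)^{w(U)}\big)\ \ge\ 1-|\hat\phi(0)|^2\ \ge\ 1-\frac{|\operatorname{supp}\mu|}{|W_1|}.$$
Thus $|\operatorname{supp}\mu|\ge|W_1|/2\ge2^{6^m}/2$. Since $v$ is a function of $a_\ell$, the graph $S$ has at least this many oriented edges. Its degrees are at most $2r$, and the lemma follows. ∎

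**Lemma 3.3.** *Suppose $g>R$, and let $x=\sum x_ww$ be supported on words of length at most $d$. Let $Z\subset\widetilde Y$. If the graph induced on the $d$-neighbourhood of $Z$ has no $R$-branching subgraph, then*
$$\|1_Z(\pi\otimes\sigma)(x)1_Z\|\le\|x\|_\lambda+d\|x\|_1/R.$$

*Proof.* Every nonempty subgraph of this graph has a vertex of degree at most $1$, or a non-backtracking path of $R$ edges whose interior vertices have degree $2$. Such a path is embedded, because the girth exceeds $R$. Dismantle the graph by repeatedly deleting such a vertex, or the edges and interior vertices of such a path. Mark one uniformly chosen edge on each deleted path.

Each edge is marked with probability at most $1/R$. The unmarked edges form a forest. Indeed, the first deletion that meets a given cycle must remove a whole path contained in that cycle.

Define a random operator by
$$T(\delta_y\otimes\xi)=\sum_wx_w\,1[\text{the path of $w$ from $y$ lies in the forest}]\;\delta_{wy}\otimes\sigma(w)\xi.$$
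Each component of the forest lifts isomorphically to a subtree of the Cayley tree of $F$. On that component, $T$ is a compression of $(\lambda_F\otimes\sigma)(x)$. So $\|T\|\le\|x\|_\lambda$ by Fell absorption.

For $y\in Z$ and $|w|\le d$, the path of $w$ from $y$ contains a marked edge with probability at most $d/R$. So the compressions to $Z$ of $(\pi\otimes\sigma)(x)$ and $\mathbb ET$ differ by the compression of $\sum_wx_w\,\pi(w)D_w\otimes\sigma(w)$, where each $D_w$ is diagonal of norm at most $d/R$. ∎

*Proof of Proposition 3.1.* Let $d\ge1$ bound the word lengths in $x$, and choose $R$ with $d\|x\|_1/R\le\varepsilon$. Let $k$ be the largest integer with
$$(2r+1)^{d(k+1)}<2^{6^m}/(4r).$$
Then $k\ge c'6^m$ for a constant $c'>0$. By Lemma 3.2, no ball of radius $d(k+1)$ in $\widetilde Y$ contains an $R$-branching subgraph.

Let $Z$ be the ball of radius $dk$ about $y$, and let $\xi$ be a unit vector. The vectors $(\pi\otimes\sigma)(x)^i(\delta_y\otimes\xi)$ with $i\le k$ are supported in $Z$. Lemma 3.3 gives
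$$\|(\pi\otimes\sigma)(x)^k(\delta_y\otimes\xi)\|\le(\|x\|_\lambda+\varepsilon)^k.$$
Sum the squares over an orthonormal basis and use (3). This yields, for the unnormalized matrix trace,
$$\mathbb E_f\operatorname{Tr}\big((\rho_f\otimes\sigma)(x)^{2k}\big)\le|Y|(\dim\sigma)(\|x\|_\lambda+\varepsilon)^{2k}.$$
Markov's inequality finishes the proof. ∎

## 4. Proof of Theorem A

If $H$ is free, put $N=H$. If $H$ is a surface group, let $N$ be the kernel of the map $H\to\mathbb Z$ given by intersection with a nonseparating simple closed curve.

**Proposition 4.1.** *Let $\mathcal X\subset\mathbb C[N]$ be a finite set of self-adjoint elements, and let $\varepsilon>0$. There is a finite group $\Gamma$ of signed permutation matrices, a quotient of $H$, such that $\|\rho(x)\|\le\|x\|_\lambda+2\varepsilon$ for every $x\in\mathcal X$ and every surjection $\rho:H\to\Gamma$.*

This implies Theorem A, as follows. Exhaust a countable $\ell^1$-dense set of self-adjoint elements of $\mathbb C[N]$, and let $\varepsilon\to0$, to obtain groups $\Gamma_n$. Any sequence of surjections $\rho_n$, of dimensions $d_n$, defines a unitary representation of $H$ in $\prod M_{d_n}/\bigoplus M_{d_n}$. Its restriction to $N$ is tempered, so it is tempered by (F1). By (F2), the resulting homomorphism on $C^*_r(H)$ is isometric, and every limit of the traces is the canonical trace. The same holds along every subsequence, so $\rho_n$ converges strongly.

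We now prove Proposition 4.1. Let $r'$ be the number of generators of $H$.

### 4.1. Finite quotients

For a finite family $\mathcal T$ of finite groups, let $H(\mathcal T)$ be the intersection of the kernels of all homomorphisms from $H$ to members of $\mathcal T$. Then
$$\log[H:H(\mathcal T)]\le\sum_{T\in\mathcal T}|T|^{r'}\log|T|.\tag{7}$$
Every surjection $H\to H/H(\mathcal T)$ has kernel exactly $H(\mathcal T)$, since its kernel contains $H(\mathcal T)$ and has the same index.

Given a free group $F$ of finite rank, embed it in $\mathrm{SL}_2(\mathbb Z)$. If $w\neq1$ has length at most $2g$, then $w-I$ has a nonzero entry of size $e^{O(g)}$. Recall that $\operatorname{lcm}(1,\dots,a)\ge2^{a-1}$. So for a suitable integer $\kappa$, the definitions
$$\mathcal T_g=\{\mathrm{SL}_2(\mathbb Z/q):2\le q\le\kappa g\},\qquad L_0=F(\mathcal T_g)$$
give a subgroup $L_0$ containing no such $w$.

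**Free case.** Put $F=H$ and $L=L_0$, and let $A$ be the trivial group.

**Surface case.** The supports of the elements of $\mathcal X$ are carried by a compact subsurface of the infinite cyclic cover with two boundary circles. For all large $k$, this subsurface embeds, with connected complement, in the cyclic cover of degree $k$. Join its two boundary circles by a band in the complement. The result has one boundary circle and genus independent of $k$. Let $F$ be its fundamental group, so that $\mathcal X\subset\mathbb C[F]$.

Fix $k$ so large that the complement has genus $l$ at least that of the subsurface. The corresponding subgroup of index $k$ is
$$H'=\Big\langle F,\alpha_1,\beta_1,\dots,\alpha_l,\beta_l\ \Big|\ \omega=\prod_i[\alpha_i,\beta_i]\Big\rangle,$$
where $\omega\in F$ is the boundary word. Since $\omega$ is a product of at most $l$ commutators, $H'$ retracts onto $F$. Put
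$$L=H\big(\{T\wr\operatorname{Sym}(k):T\in\mathcal T_g\}\big).$$
A homomorphism $H'\to T$ induces a homomorphism $H\to T\wr\operatorname{Sym}(k)$ whose kernel lies in the original kernel. Hence $L\le H'$, and the retraction maps $L$ into $L_0$. In particular,
$$L\cap F\le L_0,\qquad L^2\cap F\le L_0^2.\tag{8}$$
Choose a prime $p$ with $\kappa g+1<p\le2\kappa g+2$. For large $g$ it does not divide $[H:L^2]$. Put $L_A=H(\{(\mathbb Z/p)\wr\operatorname{Sym}(k)\})$ and $A=H/L_A$. Every homomorphism $H'\to\mathbb Z/p$ vanishes on $L_A\le H'$.

**Both cases.** Note that (8) also holds in the free case. Put $Q=H/L$, $V=L/L^2$ and $Y=Q\times V$. By (7), $\log(|A||Q|)$ is bounded by a polynomial in $g$. Also $\dim V\le r'|Q|$. So there is a constant $C$, and for each large $g$ a power of two $b\in[g,g^C]$, with
$$|A||Q|\le2^b,\qquad\dim V\le2^b.$$
Let $m=b^3$ and $W$ be as in Section 2.

### 4.2. The random representation

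Let $\mathcal P$ be the set of operators on $\ell^2(A\times Y)$ of the form
$$\delta_{(a,q,z)}\mapsto(-1)^{f_{a,q}(z)}\,\delta_{(a_0a,\ q_0q,\ z+v(q))},$$
where $a_0\in A$, $q_0\in Q$, $v\in V^Q$ and $f_{a,q}\in W$. It is a finite group, because $W$ is translation invariant.

Let $\Omega$ be the set of homomorphisms $H\to\mathcal P$ whose underlying actions on $A$ and on $Y$ are both transitive. It is nonempty: identify $Y$ with $H/L^2$ and take all signs positive. Whether a homomorphism belongs to $\Omega$ depends only on its image.

For $\rho\in\Omega$, the homomorphisms to $A$ and $Q$ are onto. The latter therefore has kernel $L$, and in the surface case the former has kernel $L_A$. The group $L$ acts transitively by translations on each fibre $\{q\}\times V$. Since $|V|=[L:L^2]$, all point stabilizers of $Y$ equal $L^2$. By (8), the action of $F$ on $Y$ satisfies (H1) and (H2).

**Lemma 4.2.** *For large $g$, every $\rho\in\Omega$ has $|\rho(H)|\le2^{5^m}$.*

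*Proof.* The images of the generators involve at most $r'2^b$ functions $f_{a,q}$. Let $W_\rho$ be the span of all their translates. By (2), $\dim W_\rho\le r'2^b|J|b4^m$. Every element of $\rho(H)$ has all its functions $f_{a,q}$ in $W_\rho$. Therefore
$$\log_2|\rho(H)|\le2^b\dim W_\rho+|Q|\dim V+b\le2^{O(b^2)}4^m.$$
This is at most $5^m$, since $m=b^3$. ∎

Call $\rho\in\Omega$ *bad* if $\|\rho(x)\|>\|x\|_\lambda+2\varepsilon$ for some $x\in\mathcal X$.

**Lemma 4.3.** *There is $c>0$ such that, for large $g$, the proportion of bad elements of $\Omega$ is at most $e^{-c6^m}$.*

*Proof.* Condition on the underlying action of $H$ on $A\times Y$. Since $\log_2(|A||Y|)\le b+2^b=o(6^m)$, any fixed power of $|A||Y|$ can be absorbed by decreasing $c$. In the free case, $\rho$ is distributed as $\rho_f$ with $f$ uniform, so Proposition 3.1 applies directly.

Consider the surface case. Let $M_0$ be the $H$-module of functions on $Y$ that lie in $W$ on each fibre, and put $M=\operatorname{Fun}(A,M_0)$. The representations with the given underlying action are the $\rho^\zeta$, for $\zeta\in Z^1(H;M)$. Here $\rho^\zeta(h)$ is the permutation matrix of $h$ followed by multiplication by $(-1)^{\zeta(h)}$.

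Let $\psi:H'\to\mathbb Z/p$ send $\alpha_1$ to $1$ and kill $F$ and the other generators. Since $L_A\le\ker\psi$, each $H'$-orbit $A'\subset A$ has an equivariant map onto $\mathbb Z/p$. Call the fibres of these maps *cells*. The cells are $F$-invariant and partition $A$. Fix a cell $O\subset A'$. We may assume that it is the fibre over $0$.

*Claim. For every $\zeta\in Z^1(F;M_0)$ there is $\tilde\zeta\in Z^1(H;M)$ with $\tilde\zeta(h)(a)=\zeta(h)$ for all $h\in F$ and $a\in O$.*

Let $M'=\operatorname{Fun}(\mathbb Z/p,M_0)$, an $H'$-module, and let $\nu=[H:L^2]$. The element $\alpha_1^\nu$ acts trivially on $M_0$ and shifts $\mathbb Z/p$ by $\nu\ne0$. Define a cocycle $F\to M'$ by $\zeta'(h)=(\delta_0+\delta_\nu)\otimes\zeta(h)$. In characteristic $2$,
$$\zeta'(\omega)=(1-\alpha_1^\nu)(\delta_0\otimes\zeta(\omega))\in IM',$$
where $I$ is the augmentation ideal of $\langle\alpha_1,\beta_1\rangle$.

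Write $\alpha=\alpha_1$ and $\beta=\beta_1$. Any cocycle satisfies
$$\zeta'([\alpha,\beta])=(1-\alpha\beta\alpha^{-1})\,\zeta'(\alpha)+(1-[\alpha,\beta]\alpha^{-1})\,\alpha\zeta'(\beta).$$
The elements $\alpha\beta\alpha^{-1}$ and $[\alpha,\beta]\alpha^{-1}$ generate $\langle\alpha,\beta\rangle$. So the right side ranges over all of $IM'$ as $\zeta'(\alpha)$ and $\zeta'(\beta)$ vary. Choose these values to make it equal to $\zeta'(\omega)$, and set $\zeta'(\alpha_i)=\zeta'(\beta_i)=0$ for $i>1$. This extends $\zeta'$ to $H'$. Pull it back to a cocycle with values in $\operatorname{Fun}(A',M_0)$.

The set $A$ is the disjoint union of the sets $hA'$, for $hH'\in H/H'$. Hence $M$ is coinduced from the $H'$-module $\operatorname{Fun}(A',M_0)$. The restriction map
$$Z^1(H;M)\to Z^1(H';\operatorname{Fun}(A',M_0))$$
is onto on coboundaries, and it induces an isomorphism on $H^1$ by Shapiro's lemma. It is therefore onto. This proves the claim.

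Choose one $\tilde\zeta$ for each $\zeta$. Let $\zeta_0\in Z^1(H;M)$ and $\zeta\in Z^1(F;M_0)$ be independent and uniform. Then $\zeta_0+\tilde\zeta$ is uniform. The cocycle $\zeta$ defines a representation $\rho_f$ of $F$ on $\ell^2(Y)$, with $f$ uniform. The map
$$\delta_{(a,y)}\mapsto\delta_y\otimes\delta_{(a,y)}$$
embeds the restriction of $\rho^{\zeta_0+\tilde\zeta}|_F$ to $\ell^2(O\times Y)$ into $\rho_f\otimes\rho^{\zeta_0}|_F$. Condition on $\zeta_0$ and apply Proposition 3.1 with $\sigma=\rho^{\zeta_0}|_F$. A union bound over the cells and over $\mathcal X$ proves the lemma. ∎

*Proof of Proposition 4.1.* Partition $\Omega$ according to the image. The class with image $\Gamma$ consists of all surjections $H\to\Gamma$. By Lemma 4.2 it has at most $2^{r'5^m}$ elements. If every class contained a bad element, the proportion of bad elements would be at least $2^{-r'5^m}$. For large $g$ this contradicts Lemma 4.3. ∎

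## 5. Extensions

*Proof of Theorem B.* The group $G$ is exact by (F4). Let $\rho_n:H\to\Gamma_n$ be as in Theorem A.

*Summing over the orbit.* Choose a characteristic finite-index subgroup $K\le H$ contained in $\ker\rho_n$. Put $K'=[K,K]K^3$, where $K^3$ is generated by cubes.

An element of $H\setminus K$ acts without fixed points on the finite graph or surface cover corresponding to $K$. By the Lefschetz formula, its trace on $H_1(K;\mathbb Z)$ is $1$ or $2$ respectively, which is less than the rank. It thus acts by a nontrivial matrix of finite order. By Minkowski's lemma this matrix is nontrivial modulo $3$. So the centre of $H/K'$ lies in $K/K'$.

Let $\bar H\trianglelefteq\bar G$ be the images of $H$ and $G$ in the finite group $\operatorname{Aut}(H/K')$. By the last paragraph, $\rho_n$ factors through $\bar H$. Put $\Pi_n=\operatorname{Ind}_{\bar H}^{\bar G}\rho_n$, regarded as a representation of $G$ with finite image. Its restriction to $H$ is a direct sum of representations $\rho_n\circ\alpha$ with $\alpha\in\operatorname{Aut}(H)$. By Theorem A, $\Pi_n|_H$ converges strongly.

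*Tensoring with the quotient.* Let $\mathcal A=\prod M_{\dim\Pi_n}$ and $\mathcal I=\bigoplus M_{\dim\Pi_n}$. Let $\Pi_\infty$ be the resulting representation of $G$ in $\mathcal A/\mathcal I$. Its restriction to $H$ is tempered. Exactness of $\Lambda$ gives, for minimal tensor products,
$$\big(\mathcal A\otimes C^*_r(\Lambda)\big)\big/\big(\mathcal I\otimes C^*_r(\Lambda)\big)=(\mathcal A/\mathcal I)\otimes C^*_r(\Lambda).$$
Together with (F1), this shows that for $x\in\mathbb C[G]$,
$$\limsup_n\|(\Pi_n\otimes\lambda_\Lambda)(x)\|=\|(\Pi_\infty\otimes\lambda_\Lambda)(x)\|\le\|x\|_\lambda.$$

Let $\sigma_k$ be strongly convergent representations of $\Lambda$ with finite image. For fixed $n$, (F3) gives $\|(\Pi_n\otimes\sigma_k)(x)\|\to\|(\Pi_n\otimes\lambda_\Lambda)(x)\|$ as $k\to\infty$. A diagonal argument yields $k_n\to\infty$ such that $\Theta_n=\Pi_n\otimes\sigma_{k_n}$ satisfies $\limsup\|\Theta_n(x)\|\le\|x\|_\lambda$ for all $x$.

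Finally, $\operatorname{tr}\Theta_n(g)=\operatorname{tr}\Pi_n(g)\operatorname{tr}\sigma_{k_n}(g)$. The first factor tends to $0$ if $1\neq g\in H$, and the second tends to $0$ if $g\notin H$. By (F3), the finite-image representations $\Theta_n$ converge strongly. ∎

*Proof of Corollary C.* The class of exact PFF groups contains finite groups and the groups $\mathbb Z^d$. It is closed under subgroups, finite-index overgroups, and the extensions in Theorem B. In particular it contains free groups, surface groups and $\mathrm{GL}_2(\mathbb Z)$.

(1) Theorem B covers $F_r\rtimes F_s$ for $r\ge2$. For smaller $r$, add free generators fixed by the action. Every finitely generated free-by-$\mathbb Z$ group embeds in some $F_r\rtimes\mathbb Z$ with $r$ finite [L, Theorem 1.2].

(2) Use the Fadell–Neuwirth sequences for pure braid groups [B],
$$1\to\pi_1(\Sigma\setminus\{n\text{ points}\})\to P_{n+1}(\Sigma)\to P_n(\Sigma)\to1.$$
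The induction starts from $P_2=\mathbb Z$ for the disc, from $P_3=\mathbb Z/2$ for the sphere, and from $P_1=\pi_1(\Sigma)$ otherwise. Pure braid groups have finite index in braid groups.

(3) The group $\operatorname{Aut}(F_2)$ is an extension with kernel $F_2$ and quotient $\mathrm{GL}_2(\mathbb Z)$. For pure mapping class groups, use the Birman exact sequence [FM]. In genus $0$, start from the thrice-punctured sphere. In genus $1$, start from the once-punctured torus, whose group is $\mathrm{SL}_2(\mathbb Z)$. With fewer punctures, the groups are finite or $\mathrm{SL}_2(\mathbb Z)$.

In genus $2$, start from the closed surface. By the Birman–Hilden theorem [FM], its mapping class group modulo the hyperelliptic involution is that of the six-punctured sphere. The level-$3$ subgroup does not contain the involution, so it embeds in the latter group.

(4) Apply Theorem B to the homotopy exact sequence of the bundle. ∎
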